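\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\def\C{\mathbb C}\def\D{\mathbb D}\def\P{\mathbb P}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cS{\mathcal S}\def\cX{\mathcal X}
\def\fb{\mathfrak b}\def\om{\omega}\def\ep{\epsilon}\def\be{\beta}
\def\lk{\mathrm{lk}}\def\pt{\mathrm{pt}}\def\ev{\mathrm{ev}}
\def\lra{\longrightarrow}

\begin{document}

\title{Linking Numbers of Holomorphic Disks\\
and Donaldson's Question on Vanishing Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Donaldson asked whether every Lagrangian sphere in a complex projective manifold is the vanishing cycle of a nodal degeneration. We show that the answer is no, even for a rational Fano threefold. The blowup of $\P^3$ along a plane cubic, with any K\"ahler form for which the exceptional divisor is thin enough, contains a Lagrangian sphere that is not a vanishing cycle for any K\"ahler structure. The obstruction is an open Gromov-Witten invariant in which bounding chains are replaced by linking numbers. The same construction produces a homologically essential Lagrangian sphere in a projective threefold whose nodal degenerations have no essential vanishing cycles.
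\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a K\"ahler manifold, $\cX\subset M$ be an analytic subspace, and $\cX\to\D$ be a proper flat holomorphic map to a disk with connected three-dimensional fibers~$X_t$. We call this map a \textsf{nodal degeneration} if $X_t$ is smooth for $t\ne0$ and all singular points of $X_0$ are ordinary double points. The smooth fibers are then symplectomorphic, and each node is the limit of a family of Lagrangian spheres in them.

We call a Lagrangian sphere $Y$ in a symplectic sixfold $(X,\om)$ a \textsf{vanishing cycle} if there are a nodal degeneration, a node $p\in X_0$, a sequence $t_j\to0$, and symplectomorphisms
\begin{equation}\label{vc_e}
\psi_j\colon X\lra X_{t_j}\qquad\hbox{such that}\qquad \psi_j(Y)\lra p .
\end{equation}
This definition is deliberately permissive. It includes the usual one via parallel transport and is invariant under all symplectomorphisms. It does not fix a complex structure on~$X$, and it allows several nodes and a singular total space.

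Donaldson~\cite{Don} asked whether every Lagrangian sphere in a complex projective manifold is a vanishing cycle. Corti and Smith~\cite{CS} proposed a null-homologous counterexample in the product of an Enriques surface with~$\P^1$, based on conifold transitions and Mori theory. Greer~\cite{Greer} proposed homologically essential counterexamples in rigid Calabi-Yau threefolds. To our knowledge, both arguments were later withdrawn. Nothing below depends on their status, and neither of them concerns a rationally connected manifold.

Our obstruction comes from open Gromov-Witten theory. A count of holomorphic disks with boundary on $Y$ jumps when the boundaries of two disks cross. Fukaya~\cite{Fuk} and Solomon and Tukachinsky~\cite{ST1} repair it by inserting bounding chains, while Welschinger~\cite{Wel} adds multi-disks weighted by linking numbers. Chen~\cite{Chen} showed that the corrections of~\cite{ST1} and~\cite{Wel} agree, because the insertion of a chain bounding a cycle can be traded for the linking number with that cycle. A count without boundary constraints also jumps when a holomorphic sphere crosses~$Y$. This is repaired by the linking numbers of spheres with $Y$ itself; see \cite{Fuk,ST2} and \cite[Sec.~1.2]{Chen}.

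We use both trades. They give a finite count that can be evaluated near a degenerate almost complex structure. The positivity assumption of~\cite{Chen} is not available here, since a class of Maslov index zero takes part. A general virtual construction of open invariants appears in~\cite{HH}, but we need only one mod~2 count and prove its invariance by classical methods.

\subsection{Main theorem}

Let $C\subset\P^3$ be a smooth plane curve of degree $d\ge3$ and $X$ be the blowup of $\P^3$ along~$C$. The group $H_2(X;\Z)$ is freely generated by the class $\ell$ of a general line and the class $e$ of a fiber of the exceptional divisor.

\begin{thm}\label{main_thm}
There exists $\ep_0>0$ with the following property. For every K\"ahler form $\om$ on $X$ with $\om(\ell)=1$ and $\ep\equiv\om(e)<\ep_0$, there is a null-homologous Lagrangian sphere $Y\subset(X,\om)$ such that
\begin{enumerate}[label=(V\arabic*),leftmargin=*]
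\item\label{V1_it} for every $\om$-tame almost complex structure $J$ and every $q\in X-Y$, some nonconstant $J$-holomorphic sphere, or disk with boundary on~$Y$, of area at most $1-2\ep$ passes through~$q$;
\item\label{V2_it} $Y$ is not a vanishing cycle.
\end{enumerate}
\end{thm}

If $\ep$ is rational, $\om$ can be taken to be a multiple of the form induced by a projective embedding. Theorem~\ref{main_thm} thus answers Donaldson's question in the negative. If $d=3$, then $X$ is a Fano threefold.

The sphere arises as follows. Gromov's $h$-principle lets $C$ degenerate, as a symplectic surface, to a union $C_1\cup C_2$ with one node and with components of degrees $d-2$ and~2. The blowup then acquires an ordinary double point, whose vanishing sphere is~$Y$. Our invariant of $Y$ is the parity of the number of lines through a general point that meet $C_1$ and $C_2$ at distinct points. This number is congruent to $2(d-2)-1$, so it is odd. On the other hand, the invariant is zero for every vanishing cycle.

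The use of the $h$-principle and blowups to leave the K\"ahler category goes back to McDuff~\cite{McD}. The bounding chain we choose for $Y$ is the one familiar from conifold transitions~\cite{STY}. Linking numbers of closed curves with vanishing spheres also appear in~\cite{LLW}.

\subsection{Homologically essential spheres}

A non-separating node in place of a separating one gives an essential sphere.

\begin{thm}\label{ess_thm}
There exist a simply connected smooth projective threefold~$X'$, a K\"ahler form $\om'$ on $X'$ with integral periods, and a Lagrangian sphere $Y'\subset(X',\om')$ with $[Y']\ne0$ in $H_3(X';\Q)$ such that the following holds. In every projective nodal degeneration with a fiber biholomorphic to~$X'$, the vanishing spheres of all nodes are rationally null-homologous.
\end{thm}

Thus $Y'$ is not the vanishing sphere of a degeneration of $X'$ under any identification of the fibers. The idea of deducing such a statement from rigidity is Greer's~\cite{Greer}. Unlike Theorem~\ref{main_thm}, Theorem~\ref{ess_thm} refers to a given complex structure. Our examples are blowups with thin exceptional divisors. We do not address Donaldson's question for surfaces, for minimal threefolds, or for the anticanonical class on a Fano threefold.

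\section{Preliminaries}

Sections~\ref{surf_subs} and~\ref{blow_subs} contain the flexibility statements used to construct the spheres. Section~\ref{mod_subs} lists the facts about holomorphic curves that we rely on, and Section~\ref{inv_subs} defines the invariant.

\subsection{Symplectic surfaces}\label{surf_subs}

\begin{lmm}\label{h_lmm}
Let $(Z,\om)$ be a simply connected closed symplectic sixfold, $\Sigma$ be a closed connected oriented surface, and $\be\in H_2(Z;\Z)$ be a class with $\om(\be)>0$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Every germ at a finite subset of $\Sigma$ of a symplectic immersion into~$Z$ extends to a symplectic immersion of $\Sigma$ representing~$\be$.
\item Any two symplectic embeddings of $\Sigma$ representing $\be$ are isotopic through symplectic embeddings.
\end{enumerate}
\end{lmm}

\begin{proof}
Fix an area form $\sigma$ on $\Sigma$ of total area $\om(\be)$, agreeing with the given germ in~(1). By Moser's theorem, we can assume in~(2) that both embeddings pull $\om$ back to~$\sigma$.

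Since $\dim\Sigma\le\dim Z-4$, the immersions $\phi$ with $\phi^*\om=\sigma$ satisfy the $h$-principle in its relative and parametric forms; see \cite[Sec.~3.4.2]{Gro} and \cite[Ch.~16]{EM}. A formal solution consists of a map $\phi$ with $\phi^*[\om]=[\sigma]$ and a fiberwise symplectic bundle map $T\Sigma\to\phi^*TZ$. As $Z$ is simply connected, the homotopy classes of maps $\Sigma\to Z$ correspond to the elements of $H_2(Z;\Z)$. The space of linear symplectic maps $\R^2\to\R^6$ is homotopy equivalent to~$S^5$. So there is no obstruction to extending a formal solution over $\Sigma$ or $\Sigma\times[0,1]$.

This gives~(1) and a path of symplectic immersions in~(2). A generic path of immersions of a surface into a six-manifold consists of embeddings, and being symplectic is an open condition.
\end{proof}

Now let $(Z,\om)$ be a closed K\"ahler threefold. A \textsf{one-nodal symplectic curve} in $Z$ is a connected image $C_0$ of a symplectic immersion of a closed surface with exactly one double point~$o$, such that
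$$C_0=\{xy=0,\ z=0\}\qquad\hbox{near}~o$$
for some holomorphic coordinates $(x,y,z)$. Its \textsf{genus} is that of the surface obtained by smoothing the node.

\begin{lmm}\label{germ_lmm}
For every such $C_0$, there exist
\begin{itemize}[leftmargin=*]
\item an $\om$-tame almost complex structure $J_0$ on $Z$ that is integrable near $C_0$ and equals the given complex structure near~$o$,
\item a smooth $J_0$-complex surface $S\supset C_0$, and
\item a proper holomorphic map $f\colon S\to\D$ to a small disk with $f^{-1}(0)=C_0$,
\end{itemize}
such that $o$ is the only critical point of~$f$, and $S=\{z=0\}$ and $f=xy$ near~$o$.
\end{lmm}

\begin{proof}
Choose a tame complex structure on $TZ|_{C_0}$ that preserves the tangent planes of $C_0$ and is the given one near~$o$. Choose a complex complement $N$ to $T(C_0-o)$ that is spanned near $o$ by the two remaining coordinate directions.

For $k,k'\in\Z$, the pairs $(xy,x^kz)$ and $(xy,y^{k'}z)$ trivialize $N$ over the punctured $x$- and $y$-branches, respectively. The determinant identifies $\pi_1(GL_2\C)$ with~$\Z$, and every component of $C_0-o$ contains a punctured branch. We can thus choose $k$ and $k'$ so that these trivializations extend over $C_0-o$.

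A tubular neighborhood now identifies a neighborhood of $C_0-o$ in $Z$ with a neighborhood of the zero section in $(C_0-o)\times\C^2$. We can arrange that this identification has complex linear differential along $C_0-o$ and is given near the punctures by $(x;xy,x^kz)$ and $(y;xy,y^{k'}z)$. The product complex structure then agrees with the given one near~$o$. It is tame along $C_0$, and hence near~$C_0$. We extend it to a tame $J_0$ on~$Z$. Away from~$o$, let $f$ be the first coordinate on $\C^2$ and $S$ be the zero set of the second.
\end{proof}

\subsection{Blowups}\label{blow_subs}

Suppose $J$ is an $\om$-tame almost complex structure on a manifold $Z$ and is integrable near a $J$-complex submanifold~$C$. It lifts to the blowup $\pi\colon\widetilde Z\to Z$ along~$C$. Let $E$ be the exceptional divisor. Choose a Hermitian metric on $\mathcal O(-E)$ whose Chern form $\theta$ is supported near $E$ and is positive on the fibers of $E\to C$.

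The quantity $\pi^*\om(v,Jv)$ is nonnegative and vanishes only on the vectors tangent to these fibers. Therefore the closed form
\begin{equation}\label{omep_e}
\om_\ep\equiv\pi^*\om+\ep\,\theta
\end{equation}
tames $J$ over any given compact set if $\ep>0$ is small. It is K\"ahler over the locus where $(\om,J)$ is. A line in a fiber of $E$ has area~$\ep$.

\begin{lmm}\label{blow_lmm}
Let $(Z,\om)$ be a closed symplectic sixfold and $(C,J,\theta)$ and $(C',J',\theta')$ be as above, with $C$ and $C'$ closed surfaces. If $C$ and $C'$ are isotopic through embedded symplectic surfaces, then the two blowups with the forms~\eqref{omep_e} are symplectomorphic for all sufficiently small~$\ep$.
\end{lmm}

\begin{proof}
We first join $(C,J)$ to $(C',J')$ by a smooth path of pairs of the same kind. Identify a neighborhood of $C$ with a neighborhood of the zero section in a $J$-complex complement $N$ to~$TC$. Pull $J$ back by the fiberwise multiplication by $s\in(0,1]$. The resulting germs are integrable and agree with $J$ along~$C$, so they are tame. As $s\to0$, they converge smoothly to the complex structure of the holomorphic normal bundle. The same applies to $(C',J')$.

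A germ of this linear kind is determined by a tame complex structure on $TZ|_C$ preserving~$TC$, a complex complement, a $\bar\partial$-operator on it, and a tubular neighborhood. These choices form a connected space and can be carried along the isotopy. This yields a path of germs. It extends to a path of tame structures on~$Z$, because the space of tame complex structures on a symplectic vector space is contractible.

The blowups along this path form a smooth family. By convexity, $\theta$ and $\theta'$ are joined by a path of admissible Chern forms. For small~$\ep$, the forms~\eqref{omep_e} are then a path of cohomologous symplectic forms, and Moser's theorem applies.
\end{proof}

\subsection{Moduli spaces}\label{mod_subs}

Let $Y$ be a Lagrangian sphere in a closed symplectic sixfold $(X,\om)$. Since $H_1(Y)=H_2(Y)=0$, we identify $H_2(X,Y;\Z)$ with $H_2(X;\Z)$. The Maslov index is then~$2c_1$.

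For a tame~$J$, a \textsf{curve} is a nonconstant $J$-holomorphic sphere, or disk with boundary on~$Y$, up to reparametrization. It is \textsf{simple} if it has a dense open set of injective points. A \textsf{stable disk} is an element of the Gromov compactification of a space of disks. This includes a sphere meeting~$Y$, viewed as a disk with collapsed boundary. We use Gromov compactness and the following standard facts.

\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item\label{M1_it} The image of a curve $u$ is the union of the images of simple curves $v_i$ such that $[u]=\sum m_i[v_i]$ with $m_i\ge1$. If $u$ is a sphere, there is only one~$v_i$, and it is a sphere. The preimage of a point under a curve is finite. See \cite[Ch.~2]{MS} and~\cite{Laz}.

\item\label{M2_it} For a generic~$J$, the simple spheres and the simple disks in a class $\be$ form manifolds of dimension $2c_1(\be)$. Over a generic path of $J$'s, the dimension is larger by one. The analogous statements hold for pairs of simple curves neither of whose images contains the other. The evaluation maps at distinct marked points, and the $1$-jet evaluation maps for spheres, can be made transverse to any countable collection of submanifolds. It suffices to vary $J$ on an open set that meets all curves under consideration. See \cite[Ch.~3, 6]{MS}, \cite{BC}, and~\cite{CM}. In particular, passing through a given point of $X-Y$ lowers the dimension by~4.

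\item\label{M3_it} Along a path of $J$'s, consider either a pair of simple disks meeting at a boundary point or a simple sphere meeting~$Y$, possibly with an interior point constraint. If this configuration is isolated and transversely cut out, then exactly one end of the corresponding one-dimensional space of disks converges to it. See \cite{BC,Wel}, \cite[Sec.~7.4.1]{FOOO}, and~\cite{ES}.
\end{enumerate}

\subsection{An open Gromov-Witten invariant}\label{inv_subs}

Assume in addition that $H_2(X;\Z)$ has a basis $B,e$ with
\begin{equation}\label{basis_e}
c_1(B)=0,\qquad c_1(e)=1,\qquad \om(B)>2\,\om(e)>0,
\end{equation}
and that $Y$ bounds a mod~2 chain $\fb$ in~$X$. Let $A=B+2e$. For the blowup of Theorem~\ref{main_thm} with $\ep<1/6$, these conditions on $H_2(X;\Z)$ hold with
$$B=\ell-4e,\qquad A=\ell-2e .$$

Fix $q\in X-Y$ and a generic~$J$. Let $\cD_\be(q)$ and $\cS_\be(q)$ be the sets of simple disks and simple spheres, respectively, in class $\be$ through~$q$. Let $\cD_B$ be the set of simple disks in class~$B$. Define
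\begin{equation}\label{Theta_e}
\Theta(Y,\fb)=\big|\cD_A(q)\big|
+\sum_{u\in\cD_{2e}(q)}\ \sum_{v\in\cD_B}\lk(\partial u,\partial v)
+\sum_{u\in\cS_A(q)}u\cdot\fb\ \in\Z_2 .
\end{equation}
Here $\lk$ is the linking number in~$Y$. The second term counts the disks of class $2e$ through $q$ with a boundary point on a chain in $Y$ that bounds the boundaries of all disks of class~$B$. It is the two-component part of Welschinger's multi-disk count. The last term weights each sphere by its linking number with~$Y$.

\section{Proof of Theorem~\ref{main_thm}}

\subsection{Three propositions}

\begin{prp}\label{inv_prp}
Under the assumptions of Section~\ref{inv_subs}, the sums in~\eqref{Theta_e} are finite and well defined. The number $\Theta(Y,\fb)$ does not depend on $q$ or on the generic~$J$.
\end{prp}

\begin{prp}\label{odd_prp}
Let $X$ be as in Theorem~\ref{main_thm}. There exists $\ep_0\in(0,1/6)$ such that, for every $\om$ as in that theorem, $(X,\om)$ contains a null-homologous Lagrangian sphere $Y$ with $\Theta(Y,\fb)=1$ for some bounding chain~$\fb$.
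\end{prp}

\begin{prp}\label{vc_prp}
Let $(X,\om)$ be a closed symplectic sixfold and $a>0$. Suppose that the genus~0 Gromov-Witten invariants
\begin{equation}\label{GW_e}
\big\langle\pt,\om^2,\ldots,\om^2\big\rangle_\be\qquad\hbox{with}\qquad 0<\om(\be)\le a
\end{equation}
all vanish. If $Y\subset X$ is a vanishing cycle, then there are a tame $J$ and a point $q\in X-Y$ such that no curve of area at most $a$ passes through~$q$.
\end{prp}

Proposition~\ref{odd_prp} is proved in Sections~\ref{sph_subs} and~\ref{comp_subs}. Propositions~\ref{vc_prp} and~\ref{inv_prp} are proved in Sections~\ref{kahler_subs} and~\ref{invpf_subs}, respectively.

\begin{proof}[Proof of Theorem~\ref{main_thm}]
Take $\ep_0$ and $Y$ as in Proposition~\ref{odd_prp}, and let $a=\om(A)=1-2\ep$. Suppose that, for some tame~$J$, no curve of area at most $a$ passes through a point $q\in X-Y$. By Gromov compactness, the same holds for all nearby~$J$. The sets $\cD_A(q)$, $\cD_{2e}(q)$, and $\cS_A(q)$ are then empty for some generic~$J$. This contradicts $\Theta(Y,\fb)=1$ and establishes~\ref{V1_it}.

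Next consider the standard complex structure on~$X$. Let $H$ be the pullback of the hyperplane class and $E$ be the exceptional divisor. The proper transform $\Pi$ of the plane containing $C$ has class $H-E$. If a holomorphic sphere $u$ passes through a point outside of $\Pi\cup E$, then $H\cdot u\ge1$ and $(H-E)\cdot u\ge0$. Thus
$$\om(u)=H\cdot u-\ep\,E\cdot u\ \ge\ (1-\ep)\,H\cdot u\ >\ a .$$
No stable map of area at most $a$ passes through such a point, so the invariants~\eqref{GW_e} vanish. Proposition~\ref{vc_prp} and~\ref{V1_it} now imply~\ref{V2_it}.
\end{proof}

\subsection{Lagrangian spheres from nodal curves}\label{sph_subs}

Let $(Z,\om)$ be a simply connected closed K\"ahler threefold and $C\subset Z$ be a smooth connected complex curve. Suppose $C_0\subset Z$ is a one-nodal symplectic curve with the same homology class and genus as~$C$. Take $J_0$, $S$, and $f$ as in Lemma~\ref{germ_lmm}. The fibers $C_t=f^{-1}(t)$ with $t\ne0$ are smooth $J_0$-holomorphic curves of the same class and genus as~$C$.

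The graph $\cC\subset Z\times\D$ of $f$ is a complex submanifold. Let
$$\pi\colon\cX\lra Z\times\D$$
be the blowup along~$\cC$, with exceptional divisor~$\cE$. The fiber $X_t$ of $\cX$ over $t\ne0$ is the blowup of $(Z,J_0)$ along~$C_t$. We denote its almost complex structure by~$J_t$.

Near $(o,0)$, the submanifold $\cC$ is given by $z=xy-t=0$. In one of the two standard charts on the blowup, $t$ is a coordinate. The other chart has coordinates $(x,y,z,w)$ with
\begin{equation}\label{chart_e}
t=xy-zw,\qquad \cE=\{z=0\}.
\end{equation}
The origin $p$ of this chart is thus the only critical point of $\cX\to\D$, and it is nondegenerate.

We shrink $\D$ slightly, fix a small $t_0>0$, and apply~\eqref{omep_e} to the product symplectic form on $Z\times\D$. For small~$\ep$, this gives a form on $\cX$ that tames the almost complex structure and is K\"ahler near~$p$. The points over $[0,t_0]$ that are carried to $p$ by parallel transport form a smoothly embedded Lagrangian ball $\Delta\subset\cX$, the Lefschetz thimble; see \cite[Sec.~1.3]{Sei}. It meets $X_0$ only at~$p$. For $t\in(0,t_0]$, the intersection
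$$Y_t\equiv\Delta\cap X_t$$
is a Lagrangian sphere, and parallel transport identifies all pairs $(X_t,Y_t)$.

\begin{lmm}\label{sph_lmm}
The following hold for all sufficiently small~$\ep$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Each $X_t$ with $t\in(0,t_0]$ is symplectomorphic to the blowup of $Z$ along $C$ with any K\"ahler form in the class~\eqref{omep_e}.
\item If $o$ does not separate $C_0$, then $[Y_t]\ne0$ in $H_3(X_t;\Q)$.
\item Suppose $o$ separates $C_0$ into $C_1$ and~$C_2$. Let $E_1\subset X_0$ be the part of $\cE$ over~$C_1$. For small~$t$, the sphere $Y_t$ bounds a chain $\fb_t$ in $X_t$ with the following property. If spheres $u_t$ in $X_t$ converge to a sphere $u$ in $X_0-\{p\}$, then $u_t\cdot\fb_t=u\cdot E_1$ mod~2 for all small~$t$.
\end{enumerate}
\end{lmm}

\begin{proof}
By Lemma~\ref{h_lmm}(2), $C_{t_0}$ is isotopic to $C$ through embedded symplectic surfaces. Lemma~\ref{blow_lmm} then gives~(1) for $t=t_0$ and one K\"ahler form. The general case follows from parallel transport and Moser's theorem.

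For small~$t$, the sphere $Y_t$ is homologous up to sign, in a small Milnor fiber at~$p$, to
$$Y_t'=\big\{y=\bar x,\ z=-\bar w,\ |x|^2+|w|^2=t\big\}.$$
If $o$ is non-separating, choose a loop in $C_t$ that crosses the neck $\{xy=t\}$ once, along the arc $x\in\R^+$. The part of $\cE$ over this loop is an oriented three-cycle in~$X_t$. By~\eqref{chart_e}, it meets $Y_t'$ only at $(\sqrt t,\sqrt t,0,0)$, and it does so transversely. This gives~(2).

In~(3), we can assume that $C_1$ is the $x$-branch. Then $E_1=\{y=z=0\}$ in the chart~\eqref{chart_e}. The set
$$\Big\{y=\lambda\bar x,\ z=-\lambda\bar w\colon\ \lambda=\frac{t}{|x|^2+|w|^2}\le1\Big\}$$
is a four-manifold in $X_t$ with boundary~$Y_t'$. As $t\to0$, it converges smoothly to $E_1$ away from~$p$. The family $\cX$ is smoothly trivial outside of a neighborhood of~$p$. We can thus extend this four-manifold to a chain that bounds $Y_t'$ and converges to $E_1$ on compact subsets of $\cX-\{p\}$. Adding a chain between $Y_t'$ and $Y_t$ near $p$ yields~$\fb_t$.
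\end{proof}

\subsection{Main computation}\label{comp_subs}

\begin{proof}[Proof of Proposition~\ref{odd_prp}]
Let $Z=\P^3$, with lines of area~1. By Lemma~\ref{h_lmm}(1) and general position, there is a one-nodal symplectic curve $C_0=C_1\cup C_2$ in which $C_1$ has degree $d-2$ and the genus of~$C$, while $C_2$ has degree~2 and genus~0. It has the same class and genus as~$C$. Take $J_0$ as in Lemma~\ref{germ_lmm}, and fix a point $q$ outside of a neighborhood of~$S$.

\smallskip\noindent
{\it Step 1: lines through $q$.}
We call the $J_0$-holomorphic spheres of degree~1 \textsf{lines}. They have minimal area, so they are simple and do not bubble. After perturbing $J_0$ near~$q$, \ref{M2_it} gives the following.
\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item\label{G1_it} The lines with a marked point at $q$ form a closed four-manifold~$P$. The node $o$ is a regular value of the evaluation map $\ev\colon U\to\P^3$ on the universal family $U\to P$.
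\item\label{G2_it} A line through $q$ and $o$ is transverse to $S$ at~$o$, and no other point of its domain is mapped to~$C_0$.
\item\label{G3_it} Any other line through $q$ meets $C_0$ at no more than two points of its domain, and its derivative at these points is not tangent to~$C_0$. The lines that meet $C_0$ twice are cut out transversely. We call them \textsf{secants}.
\end{enumerate}
Indeed, meeting $C_0$ is a condition of codimension~2 on~$P$, and passing through $o$ is of codimension~4. Each of the excluded configurations has codimension at least~6. By \ref{G2_it} and~\ref{G3_it}, the two intersection points of a secant can neither collide nor approach~$o$. The set of secants is thus finite.

Let $N$ be the number of secants that meet both $C_1$ and~$C_2$. Consider the map
$$\ev\times\ev\colon U\times_PU\lra\P^3\times\P^3$$
from a closed eight-manifold. Since lines do not bubble, its mod~2 homology class and the mod~2 degree of $\ev$ can be computed with the standard complex structure. So $\ev$ has odd degree. By projection from $q$ and B\'ezout's theorem, the intersection number of $\ev\times\ev$ with $C_1\times C_2$ is $2(d-2)$ mod~2.

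The intersection points off the diagonal of $U\times_PU$ are the $N$ secants above. Those on the diagonal are the points of $\ev^{-1}(o)$. The latter are transverse: $\ev$ is a local diffeomorphism there by~\ref{G1_it}, and the direction of the line is complementary to $T_oC_1\oplus T_oC_2=T_oS$ by~\ref{G2_it}. Therefore
\begin{equation}\label{N_e}
N\equiv2(d-2)-1\equiv1\pmod 2 .
\end{equation}

\smallskip\noindent
{\it Step 2: limits of curves.}
Construct $\cX$, $\Delta$, and $Y_t$ from this $J_0$ as in Section~\ref{sph_subs}. Choose $\ep_0<1/6$ so that Lemma~\ref{sph_lmm} applies for all $\ep<\ep_0$, and fix such an~$\ep$. We view $q$ as a point of each~$X_t$.

Let $t_j\to0$ and $u_j$ be a sequence of stable spheres, or of stable disks with boundary on~$Y_{t_j}$, in $(X_{t_j},J_{t_j})$. Suppose that they pass through $q$ and represent $A=\ell-2e$ or~$2e$. The boundaries lie on the fixed Lagrangian $\Delta\subset\cX$, so a subsequence Gromov converges in~$\cX$. The limit lies in $X_0$, which meets $\Delta$ only at~$p$. Its disk components are thus constant. The limit is a tree of spheres through $q$ in the same class, and it contains $p$ if the $u_j$'s are disks.

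A component that is contracted by $\pi$ covers a fiber of $\cE$. It misses $q$ and has negative intersection with $\cE$ if it is nonconstant. Some component is therefore not contracted, which rules out the class~$2e$. In the class~$A$, there is exactly one such component, and it is the proper transform $\widetilde u$ of a line $u$ through~$q$. Since $\cE\cdot A=2$, we have $\cE\cdot\widetilde u\ge2$, with equality only if the limit has no other nonconstant component.

The number $\cE\cdot\widetilde u$ is the total order of vanishing along $u$ of the ideal of~$C_0$. Near $o$, this ideal is $(z,xy)$. So $\cE\cdot\widetilde u=1$ for the lines in~\ref{G2_it}. By~\ref{G3_it}, $u$ must then be a secant, and the limit is $\widetilde u$ alone. In particular, it misses~$p$. We conclude that, for small~$t$,
\begin{itemize}[leftmargin=*]
\item no stable disk in $X_t$ of class $A$ or $2e$ passes through~$q$;
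\item every stable sphere in $X_t$ of class $A$ through $q$ is close to the proper transform of a secant.
\end{itemize}

\smallskip\noindent
{\it Step 3: evaluation of $\Theta$.}
The proper transform $\widetilde u$ of a secant is regular as a sphere through $q$ in $X_0-\{p\}$. To see this, take an element of the kernel of its linearized operator that vanishes at the marked point. The differential of $\pi$ carries it, injectively, to an infinitesimal deformation of $u$ through~$q$. At each of the two intersection points, the value of this deformation lies in the sum of $TC_0$ and the tangent line of~$u$. By~\ref{G3_it}, it is an infinitesimal reparametrization. The moduli space has expected dimension zero, so the linearized operator is surjective.

Each secant thus gives exactly one sphere $u_t$ of class $A$ through $q$ in $X_t$ for small~$t$. This sphere is regular and disjoint from~$Y_t$. By Gromov compactness, this description and the absence of disks persist under a small generic perturbation of~$J_t$. The first two terms in~\eqref{Theta_e} therefore vanish.

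By Lemma~\ref{sph_lmm}(3), $u_t\cdot\fb_t$ is the parity of the number of points at which the secant meets~$C_1$. It is odd if and only if the secant meets both $C_1$ and~$C_2$. Along with~\eqref{N_e}, this gives $\Theta(Y_t,\fb_t)=1$. We transfer $Y_t$ and $\fb_t$ to $(X,\om)$ by Lemma~\ref{sph_lmm}(1). The classes $B$ and $e$ are determined by their areas and Chern numbers, so they are preserved.
\end{proof}

\subsection{K\"ahler degenerations}\label{kahler_subs}

A holomorphic sphere $u$ in a complex manifold is \textsf{free} if the pullback of the tangent bundle by $u$ is globally generated. We recall three facts from \cite[Sec.~II.3]{Kol96}, whose proofs also apply to compact complex manifolds. Every nonconstant holomorphic sphere through a very general point is free. The deformations of a free sphere cover an open set. A general such deformation avoids any given analytic subset of codimension at least~2.

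\begin{proof}[Proof of Proposition~\ref{vc_prp}]
Let $\cX\subset M$, $p$, $t_j$, and $\psi_j$ be as in~\eqref{vc_e}. Each smooth fiber is symplectomorphic to~$X$, so its invariants~\eqref{GW_e} vanish.

\smallskip\noindent
{\it Step 1: no smooth fiber contains a free sphere of area at most $a$.}
This is the argument of Koll\'ar and Ruan; see \cite[Thm.~4.2.10]{Kol98} and~\cite{Ruan}. If $X_t$ contained such a sphere, one would pass through a point $r$ through which all spheres are free. Let $\be$ be a class of minimal area among the spheres through~$r$.

By minimality, the stable maps of class $\be$ through $r$ are irreducible and simple. By freeness, they are regular. They thus form a nonempty compact complex manifold $\mathcal M$ of dimension $k=c_1(\be)-2$. The fiber integral $\kappa$ of $\om^2$ over the universal family is a semipositive $(1,1)$-form on~$\mathcal M$. It is positive on a dense open set, because the images of the spheres vary. Hence
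$$\big\langle\pt,\underbrace{\om^2,\ldots,\om^2}_k\big\rangle_\be=\int_{\mathcal M}\kappa^k>0,$$
contrary to our assumption.

\smallskip\noindent
{\it Step 2: some smooth point $q_0\in X_0$ lies on no rational curve of area at most $a$.}
Let $\widehat X_0$ be a small resolution of $X_0$; it need not be K\"ahler. Take $q_0$ to be a very general point. A rational curve through $q_0$ lifts to a free sphere in~$\widehat X_0$. A general deformation of this sphere avoids the exceptional curves and so lies in the smooth locus of~$X_0$. The map $\cX\to\D$ is a submersion along this locus. The sphere thus deforms to a free sphere of the same area in the nearby fibers. By Step~1, this area exceeds~$a$.

\smallskip\noindent
{\it Step 3: conclusion.}
Choose $q_j\in X_{t_j}$ converging to~$q_0$. For large~$j$, we have $q_j\notin\psi_j(Y)$. By Gromov compactness and Step~2, there is then no holomorphic sphere in $X_{t_j}$ of area at most $a$ through~$q_j$. It remains to exclude a sequence of holomorphic disks $u_j$ in $X_{t_j}$ through $q_j$ with boundary on $\psi_j(Y)$ and area at most~$a$.

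We use the target-local compactness theorem of Fish~\cite{Fish}. It concerns a sequence of compact holomorphic curves in a compact almost Hermitian manifold with boundary, with their boundaries mapped to the boundary. If the areas and genera are bounded, a subsequence Gromov converges outside of an arbitrarily thin collar of the boundary.

The boundaries of the $u_j$'s converge to~$p$. We apply this theorem to the parts of the $u_j$'s outside of smaller and smaller balls about $p$ in~$M$, and take a diagonal subsequence. The limit is a proper nodal holomorphic curve in $X_0-\{p\}$ of genus zero and area at most~$a$. By monotonicity, it has a nonconstant irreducible component $v\colon\Sigma\to X_0-\{p\}$ through~$q_0$.

By the theorems of Remmert and Remmert-Stein, the closure of $v(\Sigma)$ is a compact irreducible analytic curve~$\Gamma$. Since $v$ is proper, $\Sigma$ is a finite branched cover of the normalization of $\Gamma$ minus finitely many points. As $\Sigma$ has genus zero, $\Gamma$ is rational. This contradicts Step~2.

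The proposition thus holds with $q=\psi_j^{-1}(q_j)$ and with $J$ the pullback by $\psi_j$ of the complex structure of~$X_{t_j}$, for any large~$j$.
\end{proof}

\subsection{Invariance}\label{invpf_subs}

\begin{proof}[Proof of Proposition~\ref{inv_prp}]
Hamiltonian isotopies supported in $X-Y$ act transitively on $X-Y$, so we can fix~$q$. Let $(J_s)_{s\in[0,1]}$ be a generic path between two generic tame structures. By~\ref{M2_it}, every simple curve along this path has $c_1\ge0$, and every simple curve through $q$ has $c_1\ge2$.

\smallskip\noindent
{\it Step 1: degenerations.}
Let $u$ be a stable $J_s$-holomorphic sphere or disk of class $\be\in\{A,2e,B\}$. If $\be\ne B$, assume that $u$ passes through~$q$. Decompose its components into simple curves by~\ref{M1_it}.

Each of these curves has class $nB+me$ with $m\ge0$. The numbers $m$, counted with multiplicities, add up to $c_1(\be)\le2$. Since areas are positive, \eqref{basis_e} implies that $n\ge0$. If $\be\ne B$, one of the simple curves passes through $q$ and so has $m=2$. This leaves two possibilities.
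\begin{enumerate}[label=(\alph*),leftmargin=*]
\item There is one simple curve, and it has multiplicity one. Comparing areas, we find that $u$ has a single nonconstant component and that this component is simple.
\item The class is $\be=A$, and there are two simple curves of multiplicity one: $v_1$ of class $2e$ through $q$ and $v_2$ of class~$B$.
\end{enumerate}

In case~(b), the curve $v_2$ misses $q$ and has larger area than~$v_1$. Neither image contains the other, so such pairs form a one-manifold by~\ref{M2_it}. The two curves meet, because the image of $u$ is connected. An intersection of their boundaries is a condition of codimension~1. An intersection that involves an interior point, or two distinct intersections, has codimension at least~2. So $v_1$ and $v_2$ are disks that meet exactly once, at a point of both boundaries.

A single component of $u$ cannot cover both $v_1$ and~$v_2$. Otherwise, the preimage of their common point would be a finite set disconnecting its domain. Thus $u$ consists of $v_1$ and $v_2$ joined at a boundary node. In particular, case~(b) does not occur for stable spheres.

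Let $\mathcal H$ be the set of configurations in case~(b) along the path. Let $\mathcal K$ be the set of simple spheres of class $A$ through $q$ along the path that meet~$Y$. Both sets are transversely cut out and, by the above, compact. So they are finite. For a fixed generic~$J$, none of these codimension~1 events occurs and no sphere of class $2e$ through $q$ or of class $B$ meets~$Y$. This shows that the sums in~\eqref{Theta_e} are finite and well defined.

\smallskip\noindent
{\it Step 2: wall-crossing.}
Denote by $\delta_1,\delta_2,\delta_3\in\Z_2$ the changes in the three terms of~\eqref{Theta_e} between $s=0$ and $s=1$.

The simple disks of class $A$ through $q$ along the path form a one-manifold. By Step~1 and~\ref{M3_it}, its ends correspond bijectively to $\mathcal H\sqcup\mathcal K$. Thus
$$\delta_1=|\mathcal H|+|\mathcal K| .$$

Next consider the one-manifold of pairs $(u,v)$ of simple disks for the same~$J_s$, with $u$ of class $2e$ through $q$ and $v$ of class~$B$. The function $\lk(\partial u,\partial v)$ is locally constant off~$\mathcal H$. It changes by one at each point of~$\mathcal H$, since the two boundaries cross transversely there. By Step~1, a sequence of pairs can fail to have a convergent subsequence only if one of the boundaries collapses to a point. By~\ref{M2_it}, the other boundary then does not collapse and does not contain this point. Far out along such a sequence, the linking number is therefore zero.

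It follows that the closure of the locus of pairs with odd linking number is a compact one-manifold. Its boundary consists of $\mathcal H$ and of its points over $s=0,1$. Thus
$$\delta_2=|\mathcal H| .$$

Finally, the simple spheres of class $A$ through $q$ along the path form a compact one-manifold by Step~1. The function $u\cdot\fb$ is locally constant off~$\mathcal K$. It changes by one at each point of~$\mathcal K$, where the sphere crosses $Y=\partial\fb$ transversely. Thus
$$\delta_3=|\mathcal K| .$$
Adding the three identities, we obtain $\delta_1+\delta_2+\delta_3=0$ in~$\Z_2$.
\end{proof}

\section{Proof of Theorem~\ref{ess_thm}}

Let $\zeta$ be a primitive cube root of unity and $T=\C/\Z[\zeta]$. Let $Z$ be the blowup of $T^3/\langle\zeta\rangle$, for the diagonal action, at its 27 singular points. This is a simply connected smooth projective threefold with $H^1(Z;TZ)=0$; see~\cite{Bea}. Fix a K\"ahler form on $Z$ with rational periods.

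Let $C\subset Z$ be the image of $T\times\{r\}$, where $r\in T^2$ is not fixed by~$\zeta$. A neighborhood of $C$ is the product of $T$ with a ball in~$\C^2$. Every small deformation of $C$ in $Z$ is therefore a translate of~$C$. Let $X'$ be the blowup of $Z$ along~$C$.

By Lemma~\ref{h_lmm}(1), applied to a sphere and a germ at two points, and by general position, the class $[C]$ is represented by a one-nodal symplectic curve of genus~1 whose node is non-separating. By parts (1) and (2) of Lemma~\ref{sph_lmm}, the blowup $X'$ with the form~\eqref{omep_e} contains a Lagrangian sphere $Y'$ with $[Y']\ne0$ in $H_3(X';\Q)$ if $\ep$ is small. We take $\ep$ rational and rescale the form to obtain~$\om'$.

Now consider a projective nodal degeneration with a fiber $X_{t_1}\cong X'$. By~\cite{FN}, a small deformation of the blowup of a compact complex manifold along a submanifold is the blowup of a small deformation of the manifold along a small deformation of the submanifold. Since $Z$ is rigid, the fibers near $X_{t_1}$ are the blowups of $Z$ along translates of~$C$. The Hodge structure
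$$H^3(X_t)\cong H^3(Z)\oplus H^1(T)(-1)$$
is thus locally constant near~$t_1$. By analytic continuation, the Hodge filtration is flat over all of $\D-\{0\}$. As $b_1(X')=0$, this Hodge structure is polarized by the intersection form. The monodromy $\tau$ preserves the integral lattice and the Hodge metric, so it has finite order.

Let $Y_1,\ldots,Y_m$ be the vanishing spheres of the nodes of~$X_0$. They are pairwise disjoint. By the Picard-Lefschetz formula,
$$\tau(\alpha)=\alpha\pm\sum_{i=1}^m k_i\,(\alpha\cdot Y_i)\,[Y_i]\qquad\forall\,\alpha\in H_3(X_t;\Q)$$
for some positive integers~$k_i$. Thus $\tau$ is unipotent. Having finite order, it is the identity. Pairing the formula with $\alpha$ gives
$$\sum_{i=1}^m k_i\,(\alpha\cdot Y_i)^2=0\qquad\forall\,\alpha\in H_3(X_t;\Q).$$
By Poincar\'e duality, $[Y_i]=0$ in $H_3(X_t;\Q)$ for every~$i$. \qed

\end{document}
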